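\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Dv}{\mathrm{Div}}
\newcommand{\Ball}{\mathrm{B}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OS}{\mathcal{O}_{\mathcal S}}
\newcommand{\pgot}{\mathfrak{p}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{convention}[theorem]{Convention}

\begin{document}

\title{Divergence in higher rank lattices and the pigeonhole principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Linear divergence of a group means that a path can be rerouted around a large ball at linear cost. Dru\c{t}u, Mozes and Sapir established this property for irreducible higher rank lattices of $\Q$-rank one and for $\SL_d(\OS)$, $d\ge 3$, by two different arguments. We give one short proof for both families. Like the original arguments, it starts from the fact that the lattice is undistorted. It then uses only the exponential decay of the volume of the cusps and the pigeonhole principle. The $\Q$-rank plays no role, so the proof applies to every irreducible lattice in a semi-simple Lie group of higher rank.
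\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The divergence}

Let $\Gamma$ be a finitely generated group, and let $a,b,c$ be points in a Cayley graph of $\Gamma$. Denote by $r$ the distance from $c$ to $\{a,b\}$. Consider the paths from $a$ to $b$ that miss the open ball of radius $\frac r2-2$ around $c$, and take the infimum of their lengths. The supremum of this quantity over all triples with $a,b$ at distance at most $n$ is the \emph{divergence function} $\Dv(n)$. In the notation of \cite{DMS} it is $\Dv_2(n;\frac12)$. The group has \emph{linear divergence} if $\Dv(n)\le Cn+C$ for some constant $C$.

Dru\c{t}u, Mozes and Sapir \cite[Theorem 1.4]{DMS} proved linear divergence for two families of groups. The first consists of the irreducible lattices of $\Q$-rank one in semi-simple Lie groups of real rank at least $2$. The second consists of the groups $\SL_d(\OS)$, where $d\ge3$ and $\OS$ is a ring of $\mathcal S$-integers in a number field $K$. They conjectured the same for all irreducible lattices in higher rank.

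\subsection{The main result of the paper}

\begin{theorem}[See Proposition \ref{examples}, Theorem \ref{general} and Corollary \ref{cones}]\label{main}
Let $\Gamma$ be an irreducible lattice in a group $G$ of one of the following types:
\begin{itemize}
\item[(a)] a connected semi-simple Lie group with finite center, of real rank at least $2$;
\item[(b)] a finite product of groups $\mathbf G_i(k_i)$, where $k_i$ is a local field and $\mathbf G_i$ is a connected almost $k_i$-simple algebraic group of $k_i$-rank at least $2$.
\end{itemize}
Then $\Gamma$ has linear divergence, and its asymptotic cones have no cut-points.
\end{theorem}

Case (a) is the conjecture, and it includes the first family above. Case (b) includes the second, because $\SL_d(\OS)$ is an irreducible lattice in $\prod_{v\in\mathcal S}\SL_d(K_v)$. Thus Theorem \ref{main} contains \cite[Theorem 1.4]{DMS} in full.

No result of \cite{DMS} is used. Apart from textbook facts, we quote two theorems, both stated in Section \ref{ss:lattices}. One is the theorem of Lubotzky--Mozes--Raghunathan that $\Gamma$ is undistorted, on which both proofs in \cite{DMS} also rest. The other is the spectral gap of $L^2(\Gamma\backslash G)$, which serves only to show that the cusps have exponentially small volume.

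\subsection{The idea of the proof}

Let $X$ be the symmetric space or building of $G$, with base point $o$. Going around a ball in $X$ is easy, because it can be done inside a flat. The difficulty is that the detour may run far from the orbit $\Gamma o$. On the other hand, a random translate of any fixed path stays within distance $t$ of $\Gamma o$, except with probability exponentially small in $t$.

Let $x,y\in\Gamma$ have length $n$. We leave $xo$ and $yo$ along two random geodesic segments, and we want to join their far ends. By the pigeonhole principle, we can freeze the relative position of the two segments and still keep a set of choices of measure $e^{-O(n)}$. The connecting path can now be fixed as well, and only its translate is random. Hence some choice keeps it within distance $O(n)$ of $\Gamma o$. This bound is crude, but its constant does not depend on the length of the segments. So we make the segments long enough for an error of this size to be harmless.

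\subsection{Earlier work}

In \cite{DMS}, the $\Q$-rank one case is handled by passing to asymptotic cones and studying horospheres in non-discrete Euclidean buildings. The case of $\SL_d(\OS)$ is handled by a ten-step reduction of matrices, which needs an effective stable range property of $\OS$ and a carefully chosen generating set. Le Boudec \cite{LB} carried the matrix argument over to function fields, and his theorem is also contained in case (b). Caprace, Dahmani and Guirardel \cite{CDG} proved linear divergence for twin building lattices, using the geometry of the twinning.

The closest work in method is that of Leuzinger and Young \cite{LY} on filling functions of lattices in Lie groups. It builds on the logarithm laws of Kleinbock and Margulis \cite{KM}. The idea of using random flats to stay near $\Gamma o$ is theirs. So is the shape of our path, which goes out, around and back \cite[Section 1.1]{LY}. Their construction gives much more than we need, including a new proof that $\Gamma$ is undistorted. We expect that linear divergence in case (a) can be extracted from it, although we know of no published deduction. It relies on random chambers at infinity, Sobolev bounds for their densities, and quantitative equidistribution. What is new here is that all of this can be replaced by the pigeonhole argument in Step 2 of Proposition \ref{key}. That argument uses only the invariance of Haar measure, so it works equally well over all local fields.

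\section{General preliminaries}

\subsection{Notation and terminology}

\begin{convention}\label{setting}
Throughout, $G$ is a second countable locally compact group acting continuously, properly and cocompactly by isometries on a CAT(0) space $(X,\dist)$. We fix a point $o\in X$, and a number $D$ such that every point of $X$ is within distance $D$ of the orbit $Go$. We also fix a finitely generated lattice $\Gamma<G$ and a Cayley graph of $\Gamma$, with metric $\dist_\Gamma$.
\end{convention}

\begin{itemize}
\item We write $|\gamma|=\dist_\Gamma(1,\gamma)$. Open balls are denoted by $\Ball(p,r)$ in $X$ and by $\Ball_\Gamma(\gamma,r)$ in the Cayley graph.
\item We put $G_r=\{g\in G\mid \dist(o,go)\le r\}$. For $r>0$ this is a compact neighborhood of the identity.
\item The Haar measure $\mu$ of $G$ is normalized so that it induces a probability measure $\nu$ on $\Gamma\backslash G$. The measure $\nu$ is invariant under right translations.
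\end{itemize}

We shall work with the following three properties.

\begin{itemize}
\item[(P1)] Any two points of $X$ lie in an isometrically embedded Euclidean plane.
\item[(P2)] There exists $L\ge1$ such that for all $\gamma,\gamma'\in\Gamma$,
$$\tfrac1L\,\dist(\gamma o,\gamma' o)\le \dist_\Gamma(\gamma,\gamma')\le L\,\dist(\gamma o,\gamma' o)+L .$$
\item[(P3)] There exist $s\ge1$ and $\eta>0$ such that for every $\phi\in L^2(\Gamma\backslash G)$ of mean zero, some $q\in G_s$ satisfies $\|\phi(\,\cdot\,q)-\phi\|^2\ge\eta\|\phi\|^2$.
\end{itemize}

\subsection{Lattices in semi-simple groups}\label{ss:lattices}

For $G$ as in Theorem \ref{main}, let $X$ be the product of the symmetric spaces and Bruhat--Tits buildings of its factors. This is a CAT(0) space on which $G$ acts properly and cocompactly. Any two of its points lie in a flat whose dimension is the total rank of $G$ (see \cite{BH}, \cite{KL}). The lattice $\Gamma$ is finitely generated \cite{Mar}.

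\begin{theorem}[Lubotzky--Mozes--Raghunathan, {\cite[Theorem A]{LMR}}]\label{lmr}
Let $\Gamma$ be an irreducible lattice in a finite product of almost simple groups over local fields, of total rank at least $2$. Then the orbit map from $\Gamma$, with a word metric, to $X$ is a quasi-isometric embedding.
\end{theorem}

\begin{theorem}[Spectral gap]\label{gap}
Let $\Gamma$ be a lattice in $G$. Suppose that $G$ is a real Lie group, or that $G$ has property $(T)$. Then the representation of $G$ on the functions of mean zero in $L^2(\Gamma\backslash G)$ has no almost invariant vectors.
\end{theorem}

For Lie groups this is \cite[Theorem 1]{BC}. For groups with property $(T)$ it holds by definition, since the representation has no non-zero invariant vector.

\begin{proposition}\label{examples}
The lattices in Theorem \ref{main} satisfy {\rm (P1)}, {\rm (P2)} and {\rm (P3)}.
\end{proposition}

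\begin{proof}
Property (P1) holds because the rank is at least $2$. Property (P2) is Theorem \ref{lmr}. In case (a) we apply that theorem after dividing $G$ by its center and its compact factors, which changes $\Gamma$ only by a finite normal subgroup. Property (P3) is Theorem \ref{gap}, since the groups of type (b) have property $(T)$ \cite[Sections 1.6 and 1.7]{BHV}.
\end{proof}

\subsection{Two volume estimates}

Both estimates are well known. For the second, see \cite{KM} in the case of Lie groups, and \cite{dlS}, with a proof due to Maucourant, in case (b). We include the standard arguments for completeness.

\begin{lemma}\label{growth}
There exist $C_0,\beta>0$ such that $\mu(G_r)\le C_0e^{\beta r}$ for all $r\ge1$.
\end{lemma}

\begin{proof}
Let $Q=G_{2D+1}$ and $k=\lceil r\rceil$. Given $g\in G_r$, cut the geodesic $[o,go]$ into $k$ equal pieces and approximate the division points by points of $Go$. This shows that $g\in Q^k$. The compact set $Q^2$ is covered by $m$ left translates of $Q$, for some $m\ge 2$. By induction, $Q^k$ is covered by $m^{k-1}$ left translates of $Q$. Hence $\mu(G_r)\le m^r\mu(Q)$.
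\end{proof}

For a real number $t$, let
$$E_t=\{\Gamma g\in\Gamma\backslash G\mid \dist(go,\Gamma o)>t\}.$$

\begin{lemma}\label{cusp}
If {\rm (P3)} holds, then there exist $C_1,\alpha>0$ such that $\nu(E_t)\le C_1e^{-\alpha t}$ for all $t$.
\end{lemma}

\begin{proof}
For all large $t$ we have $\nu(E_t)\le\frac12$. For such $t$, apply (P3) to $\phi=\mathbf 1_{E_t}-\nu(E_t)$. We get $q\in G_s$ with
$$2\,\nu(E_tq^{-1}\setminus E_t)=\|\phi(\,\cdot\,q)-\phi\|^2\ge\eta\|\phi\|^2\ge\tfrac\eta2\,\nu(E_t).$$
Both $E_t$ and $E_tq^{-1}$ are contained in $E_{t-s}$. Therefore $\nu(E_{t-s})\ge(1+\frac\eta4)\,\nu(E_t)$, and the lemma follows by iteration.
\end{proof}

\section{Linear divergence of lattices}

\begin{theorem}\label{general}
Let $G$, $X$ and $\Gamma$ be as in Convention \ref{setting}. If {\rm (P1)}, {\rm (P2)} and {\rm (P3)} hold, then $\Gamma$ has linear divergence.
\end{theorem}

We assume the three properties for the rest of the paper.

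\subsection{Paths in $X$}

\begin{definition}
A path in $X$ is \emph{$t$-shallow} if each of its points is within distance $t$ of $\Gamma o$.
\end{definition}

This notion is invariant under the action of $\Gamma$. We need three lemmas, one for each of the properties (P1)--(P3).

\begin{lemma}\label{detour}
Any two points $p,q\in X\setminus \Ball(o,3\rho)$ are joined by a path of length at most $2\,\dist(p,q)$ that avoids $\Ball(o,\rho)$.
\end{lemma}

\begin{proof}
Let $F$ be a Euclidean plane containing $p$ and $q$. If $F$ misses $\Ball(o,\rho)$, take the segment $[p,q]$. Otherwise pick $z\in F\cap\Ball(o,\rho)$. The open disc in $F$ with center $z$ and radius $2\rho$ contains $F\cap\Ball(o,\rho)$, and it contains neither $p$ nor $q$. If $[p,q]$ crosses this disc, replace the chord by the shorter arc of the boundary circle.
\end{proof}

From now on we put $\Lambda=6L^2$.

\begin{lemma}\label{push}
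Let $t\ge1$, and let $\pgot$ be a $t$-shallow path of length $\ell$ that avoids $\Ball(o,\Lambda t)$. Let $\gamma,\gamma'\in\Gamma$ be such that $\gamma o$ and $\gamma'o$ are within distance $t$ of the first and the last point of $\pgot$, respectively. Then $\gamma$ and $\gamma'$ are joined in the Cayley graph by a path of length at most $4L(\ell+t)$ that avoids $\Ball_\Gamma(1,t)$.
\end{lemma}

\begin{proof}
Cut $\pgot$ by points $p_0,\dots,p_k$ into $k\le \frac\ell t+1$ pieces of length at most $t$. Choose $\gamma_i\in\Gamma$ with $\dist(\gamma_io,p_i)\le t$, where $\gamma_0=\gamma$ and $\gamma_k=\gamma'$. By (P2),
$$\dist_\Gamma(\gamma_i,\gamma_{i+1})\le 3Lt+L\le4Lt
\qquad\text{and}\qquad
|\gamma_i|\ge\frac{(\Lambda-1)t}{L}\ge5Lt .$$
Join each $\gamma_i$ to $\gamma_{i+1}$ by a geodesic. The resulting path has length at most $4Ltk$, and it stays at distance at least $Lt\ge t$ from $1$.
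\end{proof}

\begin{lemma}\label{random}
There exists $C_2$ such that for every $t\ge0$ and every path $\pgot$ in $X$ of length $\ell$,
$$\mu\{g\in G_1\mid g\pgot\text{ is not $t$-shallow}\}\le C_2(\ell+1)e^{-\alpha t}.$$
\end{lemma}

\begin{proof}
Choose at most $\ell+1$ elements $h_j\in G$ such that every point of $\pgot$ is within distance $D+1$ of some $h_jo$. If $g\pgot$ is not $t$-shallow, then $\dist(gh_jo,\Gamma o)>t-D-1$ for some $j$. In other words, $\Gamma g$ belongs to
$$E=\bigcup_j E_{t-D-1}\,h_j^{-1}.$$
Since $\nu$ is invariant, $\nu(E)\le(\ell+1)\,\nu(E_{t-D-1})$. The fibers of the projection $G_1\to\Gamma\backslash G$ have at most $m$ elements, where $m$ is the cardinality of the finite set $\Gamma\cap G_2$. Hence the measure in the statement is at most $m\,\nu(E)$, and Lemma \ref{cusp} finishes the proof.
\end{proof}

Note that the bound in Lemma \ref{random} does not depend on the position of $\pgot$ in $X$.

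\subsection{Connecting two points of a sphere}

\begin{proposition}\label{key}
There exist $\varepsilon\in(0,1)$, $M$ and $n_0$ with the following property. If $x,y\in\Gamma$ and $|x|=|y|=n\ge n_0$, then $x$ and $y$ are joined in the Cayley graph by a path of length at most $Mn$ that avoids $\Ball_\Gamma(1,\varepsilon n)$.
\end{proposition}

\begin{proof}
Put
$$\varepsilon=\frac1{2L\Lambda},\qquad
T=\Big(1+\frac{3\beta L}{\alpha}\Big)n,\qquad
\rho=\Lambda T+2Ln,\qquad
R=3\rho+3Ln .$$
Thus $T$, $\rho$ and $R$ are fixed multiples of $n$. We assume that $n$ is large, with a threshold independent of $x$ and $y$. By (P2), the distances from $o$ to $xo$ and to $yo$ lie between $\frac nL-1$ and $Ln$.

\medskip
\noindent\textbf{Step 1. Many segments are shallow.}
Fix a geodesic segment $\sigma$ in $X$ of length $2R$ with midpoint $o$, and consider the compact set
$$U=\{g\in G_1\mid g\sigma\text{ is $\varepsilon n$-shallow}\}.$$
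By Lemma \ref{random}, $\mu(G_1\setminus U)\le C_2(2R+1)e^{-\alpha\varepsilon n}$. So $\mu(U)\ge\frac12\mu(G_1)$ for large $n$.

\medskip
\noindent\textbf{Step 2. Fixing the relative position of two segments.}
For $u\in G$ let
$$W_u=\{g\in U\mid xgu\in yU\}.$$
By Fubini's theorem and the left invariance of $\mu$,
$$\int_G\mu(W_u)\,d\mu(u)=\int_U\mu\big((xg)^{-1}yU\big)\,d\mu(g)=\mu(U)^2 .$$
If $xgu=yg'$ with $g,g'\in U$, then $\dist(o,uo)=\dist(xgo,yg'o)\le2Ln+2$. So $W_u$ is empty unless $u\in G_{2Ln+2}$. Hence there exists $u\in G_{2Ln+2}$ such that
\begin{equation}\label{many}
\mu(W_u)\ge\frac{\mu(U)^2}{\mu(G_{2Ln+2})}\ge e^{-3\beta Ln}.
\end{equation}
The last inequality holds for large $n$, by Step 1 and Lemma \ref{growth}. We fix this $u$.

\medskip
\noindent\textbf{Step 3. Joining the far ends.}
We have $\dist(o,uo)\le 3Ln$. So the endpoints of $\sigma$ and of $u\sigma$ lie outside $\Ball(o,3\rho)$, and any two of them are at distance at most $2R+3Ln\le3R$. By Lemma \ref{detour}, each endpoint of $\sigma$ is joined to each endpoint of $u\sigma$ by a path of length at most $6R$ that avoids $\Ball(o,\rho)$. Fix four such paths $\pgot_1,\dots,\pgot_4$.

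By Lemma \ref{random}, the set of $g\in G_1$ for which some $g\pgot_i$ is not $T$-shallow has measure at most
$$4C_2(6R+1)e^{-\alpha T}=4C_2(6R+1)e^{-\alpha n}\cdot e^{-3\beta Ln}.$$
For large $n$ this is smaller than the lower bound in (\ref{many}). Therefore there exists $g\in W_u$ such that all four paths $g\pgot_i$ are $T$-shallow.

\medskip
\noindent\textbf{Step 4. Returning to the Cayley graph.}
Let $g_x=xg\in xU$ and $g_y=g_xu\in yU$. The segments $g_x\sigma$ and $g_y\sigma$ are $\varepsilon n$-shallow, and their midpoints are within distance $1$ of $xo$ and $yo$, respectively. Since $\frac nL-2\ge\frac n{2L}=\Lambda\varepsilon n$ for large $n$, neither midpoint lies in $\Ball(o,\Lambda\varepsilon n)$. Balls in $X$ are convex, so one half of each segment avoids this ball. Denote these halves by $[g_xo,p]$ and $[g_yo,q]$. Choose $x',y'\in\Gamma$ such that $x'o$ and $y'o$ are within distance $\varepsilon n$ of $p$ and $q$, respectively.

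One of the paths $g_x\pgot_i$ joins $p$ to $q$. This path is $T$-shallow and avoids $\Ball(g_xo,\rho)$. The latter ball contains $\Ball(o,\Lambda T)$, because $\dist(o,g_xo)\le Ln+1\le2Ln$.

Now apply Lemma \ref{push} three times:
\begin{itemize}
\item to $[g_xo,p]$ with $t=\varepsilon n$, to join $x$ to $x'$;
\item to $g_x\pgot_i$ with $t=T\ge\varepsilon n$, to join $x'$ to $y'$;
\item to $[q,g_yo]$ with $t=\varepsilon n$, to join $y'$ to $y$.
\end{itemize}
The concatenation of the three paths avoids $\Ball_\Gamma(1,\varepsilon n)$. Its length is at most $4L(8R+3T)$, which is a fixed multiple of $n$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

It remains to move two given points out to a common sphere. We do this along bi-infinite geodesics, a device also used in \cite[Section 3.1]{DMS}.

\begin{proof}[Proof of Theorem \ref{general}]
Let $a,b,c$ be vertices of the Cayley graph with $\dist_\Gamma(a,b)\le n$, and let $r=\dist_\Gamma(c,\{a,b\})$. We shall join $a$ to $b$ outside $\Ball_\Gamma(c,\frac r2)$ by a path of length $O(n+1)$. This is enough: moving three arbitrary points to nearest vertices changes $r$ by at most $1$ and the center by at most $\frac12$, and the additive constant in the definition of $\Dv$ absorbs both changes.

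We may assume that $c=1$. If a geodesic $[a,b]$ avoids $\Ball_\Gamma(1,\frac r2)$, we are done. Otherwise it contains a point at distance more than $\frac r2$ from both $a$ and $b$. Then $r<n$, and so $|a|,|b|<2n$.

The group $\Gamma$ is infinite, since $G$ is not compact. Hence some bi-infinite geodesic passes through $a$. Suppose that both of its rays issuing from $a$ meet $\Ball_\Gamma(1,\frac r2)$, at points $z$ and $z'$. Then
$$r>\dist_\Gamma(z,z')=\dist_\Gamma(z,a)+\dist_\Gamma(a,z')>r,$$
which is absurd. So one of the rays avoids this ball. Let $N=\lceil 2n/\varepsilon+n_0\rceil$. Following that ray for at most $N+2n$ steps, we reach a vertex $x$ with $|x|=N$. In the same way we go from $b$ to a vertex $y$ with $|y|=N$.

By Proposition \ref{key}, $x$ and $y$ are joined by a path of length at most $MN$ outside $\Ball_\Gamma(1,\varepsilon N)$, and $\varepsilon N\ge\frac r2$. Altogether we have joined $a$ to $b$ outside $\Ball_\Gamma(1,\frac r2)$ by a path of length at most $(M+2)N+4n$.
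\end{proof}

\begin{cor}\label{cones}
No asymptotic cone of $\Gamma$ has a cut-point.
\end{cor}

\begin{proof}
Let $A=(a_k)^\omega$, $B=(b_k)^\omega$ and $C=(c_k)^\omega$ be distinct points in an asymptotic cone with scaling constants $d_k$. By Theorem \ref{general}, $\omega$-almost surely $a_k$ is joined to $b_k$ by a path of length $O(d_k)$ that stays at distance at least $\frac12\dist_\Gamma(c_k,\{a_k,b_k\})-2$ from $c_k$. Parametrize these paths by $[0,1]$ at constant speed. Their $\omega$-limit is a Lipschitz path from $A$ to $B$ that does not pass through $C$.
\end{proof}

Theorem \ref{main} follows from Proposition \ref{examples}, Theorem \ref{general} and Corollary \ref{cones}.

\end{document}
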